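\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\ALG}{\emph{\textbf{ALG}}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{Approximating the Asymmetric Held--Karp Bound in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves the Held--Karp relaxation
of the asymmetric traveling salesman problem within a factor
$1+\epsilon$ in time $m^{1+o(1)}/\epsilon$ on a directed graph with
$m$ edges, up to factors polylogarithmic in $1/\epsilon$. To our
knowledge, no almost-linear bound was known even for constant
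$\epsilon$. On undirected graphs the algorithm takes $\Ot(m/\epsilon)$
work and $\Ot(1/\epsilon)$ depth, improving the previous bounds of
$\Ot(m/\epsilon^2)$ work and $\Ot(1/\epsilon^4)$ depth. The method
comes from finite-buffer scheduling: each edge is weighted by the
product of a virtual queue weight and a bounded backlog. We also treat
exact degree constraints, edge capacities, and flows with covering
side constraints.
\end{abstract}

\section{Introduction}
The Held--Karp relaxation \cite{DFJ}\cite{HK} is the standard lower
bound for the traveling salesman problem (TSP), and the
constant-factor approximation algorithms for the asymmetric TSP begin
by solving it \cite{STV}\cite{TV}. It has one constraint for every cut
of the graph, so a fast algorithm must handle the constraints
implicitly. On undirected graphs, a $(1+\epsilon)$-approximation can
be found in $\Ot(m/\epsilon^2)$ time \cite{CQ}. To our knowledge, two
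questions have remained open. One is whether directed graphs admit a
running time close to linear. The other is whether the factor
$1/\epsilon^2$ can be reduced while keeping the dependence on $m$
nearly linear.

We answer both questions affirmatively, using an idea from the
wireless scheduling algorithm of Xue and Ekici \cite{XE}. They keep
every actual queue below a fixed buffer size and let virtual queues
absorb all unbounded growth. The two kinds of queues are coupled by a
\emph{product}, both in the link weights and in the Lyapunov function.
We attach a \emph{virtual queue} to each cut and a \emph{bounded
backlog} to each edge, and couple them in the same way. The resulting
algorithm runs for $\Ot(1/\epsilon)$ time slots. In each slot it
maximizes two edge-separable concave functions. This has a closed form
on undirected graphs and reduces to minimum-cost flow on directed
graphs.

The analysis allows the solution to be confined to any convex set. It
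therefore also covers: $(1)$ the subtour program with arbitrary costs
and exact degree equations; $(2)$ the $k$-edge-connected subgraph
program; and $(3)$ minimum-cost flows with covering side constraints.

Section II reviews earlier work. Section III defines the programs and
the queues. Section IV presents the algorithm and proves the main
theorems. Section V gives the three extensions, and Section VI
concludes. Three implementation lemmas are proved in the appendices.

\section{Related Work}
Approximation schemes for the Held--Karp bound go back to \cite{PST}.
For undirected graphs, Chekuri and Quanrud \cite{CQ} reached
$\Ot(m/\epsilon^2)$ time by combining multiplicative weights with
Karger's tree packings \cite{K00}. Koh, Weinstein and
Yingchareonthawornchai \cite{KWY} gave a parallel algorithm with
$\Ot(m/\epsilon^4)$ work and $\Ot(1/\epsilon^4)$ depth. Both use the
fact that the undirected program is a pure covering program. The
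directed program also has flow conservation equations, whose
coefficients have both signs. Cutting plane methods \cite{JLSW} solve
it to high accuracy, at a cost cubic in $m$.

For \emph{explicit} packing and covering programs, a $1/\epsilon$ rate
with nearly linear work is known sequentially \cite{AO}\cite{WRM}, and
was recently obtained in parallel by Diakonikolas and Kornowski
\cite{DK}. These work bounds count the nonzero entries of the
constraint matrix. They do not give our results, since even the
minimum cuts of a graph can number $\Omega(n^2)$.

Product-form weights were used for finite buffers in
\cite{GLS}\cite{LMS}, and \cite{XE} made the unbounded factor a
virtual queue. In optimization, a similar product is the basis of
Sherman's area convexity \cite{Sh}. The closest construction to ours
is that of Boob, Sawlani and Wang \cite{BSW}, who multiply a dual
weight by the entropy of a primal variable. Their iteration count is
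$\Ot(w/\epsilon)$, where the width $w$ is the largest number of
variables in a constraint, and for cuts $w$ can be $\Omega(m)$. Chen,
Graur and Sidford \cite{CGS} use almost-linear-time flow algorithms
inside an accelerated method for directed multicommodity flow.

Our algorithm differs from these works in having three properties at
once. Its iteration count is independent of the width. It permits an
arbitrary convex side constraint. Its constraint weights factor over
the edges, so they never have to be listed. We also use several known
tools: drift-plus-penalty analysis \cite{Ne}, the two-step update of
mirror-prox \cite{Nem}, exponential multipliers \cite{TB}, and the
reuse of one tree packing throughout an epoch \cite{CQ}.

\section{Network Model}
\subsection{Network Elements}
Let $G$ be a connected graph without loops, with $n\geq3$ nodes, edge
set $\E$ of size $m$, and costs $c_e\geq0$. If $G$ is directed, we
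assume that it is strongly connected. A \emph{cut} is the set of all
edges, in either direction, with exactly one end in a given nonempty
proper subset of the nodes. For $S\subseteq\E$ we write
$x(S)=\sum_{e\in S}x_e$. The Held--Karp bound is
\begin{equation}\label{e:hk}
\HK=\min\{c\cdot x:\ x\in\mathcal{C},\ x(S)\geq2
\mbox{ for every cut }S\}.
\end{equation}
If $G$ is undirected, $\mathcal{C}$ is the nonnegative orthant, and
$\HK$ equals the value of the subtour program on the shortest-path
metric of $G$ \cite{GB}. If $G$ is directed, $\mathcal{C}$ is the cone
of nonnegative circulations. A circulation crosses every cut equally
in both directions, so (\ref{e:hk}) is then the usual relaxation of
the asymmetric TSP \cite{STV}\cite{TV}.

We solve the more general program
\begin{equation}\label{e:gen}
\OPT=\min\{c\cdot x:\ x\in\Pp,\ x(S)\geq1\mbox{ for every cut }S\},
\end{equation}
where $c\in[0,1]^\E$, $u\geq2$, and $\Pp\subseteq[0,u-1]^\E$ is
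compact and convex. We assume that (\ref{e:gen}) is feasible. Let
$\epsilon\in(0,1)$ be the tolerance for the cuts and $\gamma\in(0,1)$
the tolerance for the cost. Put $\ell=\ln\frac{mu}{\epsilon\gamma}$.
The notation $\Ot$ hides powers of $\ell$; for (\ref{e:hk}) we will
have $\ell=O(\log\frac{m}{\epsilon})$.

Operations on real numbers, including $\exp$, $\ln$ and rounding, have
unit cost. ``With high probability'' (w.h.p.) means with probability
at least $1-m^{-k}$, for any constant $k$ fixed in advance.

\subsection{Network Constraints and Approaches}
To keep the variables away from zero, define
\begin{displaymath}
\delta=\frac{\epsilon}{3m},\qquad
\K=\Pp+\delta\mathbf{1}\subseteq[\delta,u]^\E .
\end{displaymath}
Let $x^*\in\K$ be an optimal solution of (\ref{e:gen}) shifted by
$\delta\mathbf{1}$. Then $x^*(S)\geq1$ for every cut $S$.

The algorithm works in epochs. Each epoch fixes a list $\F$ of $M$
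cuts, with repetitions allowed, and runs for $T$ time slots. Slot $t$
has a state $x_t\in\K$ and selects a service vector $z_t\in\K$. We use
two kinds of queues.

$(1)$ Each $S\in\F$ has a \emph{virtual queue} with arrival rate $1$
and service $z_t(S)$:
\begin{equation}\label{e:X}
X_S(t+1)=X_S(t)+1-z_t(S),\qquad X_S(0)=0.
\end{equation}
If $X_S(T)/T$ is small, the average service nearly satisfies the
constraint of $S$. For a step size $\eta>0$, the virtual weights of
cuts and of edges are
\begin{equation}\label{e:q}
q_S(t)=\frac1M\exp(\eta X_S(t)),\qquad
b_e(t)=\sum_{S\in\F:\,e\in S}q_S(t).
\end{equation}
We allow $X_S(t)$ to be negative. Then $q_S(t)$ is a common scalar
times a product over the edges of $S$.

$(2)$ Each edge has a \emph{backlog} $U_e(t)=\ln(u/x_{t,e})$, which
obeys the deterministic bound
\begin{displaymath}
0\leq U_e(t)\leq\Lambda,\qquad\Lambda\triangleq\ln(u/\delta)>1.
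\end{displaymath}
Thus $\Lambda$ plays the role of a buffer size. On $[\delta,u]$ we use
the concave function
\begin{displaymath}
\phi(\xi)=\xi\Big(1+\frac{1+\ln(u/\xi)}{\Lambda}\Big),\qquad
\phi'(\xi)=1+\frac{\ln(u/\xi)}{\Lambda},
\end{displaymath}
and we write $\psi_S(x)=\sum_{e\in S}\phi(x_e)$. The buffer bound
gives
\begin{equation}\label{e:phi}
1\leq\phi'(\xi)\leq2,\qquad \xi\leq\phi(\xi)\leq3\xi .
\end{equation}
The gap between $\phi$ and its tangent at $\xi$ is
\begin{equation}\label{e:d}
d(\xi',\xi)\triangleq\phi(\xi)+\phi'(\xi)(\xi'-\xi)-\phi(\xi')
=\frac{\xi'\ln(\xi'/\xi)-\xi'+\xi}{\Lambda}
\geq\frac{(\sqrt{\xi'}-\sqrt{\xi})^2}{\Lambda},
\end{equation}
where we used $\ln(\xi'/\xi)\geq2(1-\sqrt{\xi/\xi'})$.

The algorithm accesses $\F$ and $\K$ only through two operations.
\begin{itemize}
\item A \emph{moment query} takes $\omega,a\in\mathbb{R}^\E$. For
every edge $e$ it returns
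$\sum_{S\ni e}\exp(-\omega(S))$ and
$\sum_{S\ni e}a(S)\exp(-\omega(S))$, with sums over $S\in\F$.
\item An \emph{entropy step} takes a tolerance $\zeta>0$ and a
function $g(y)=\mbox{const}+\sum_e(a_ey_e-a'_ey_e\ln y_e)$ with all
$a'_e\geq0$. It returns $x\in\K$ such that
\begin{equation}\label{e:vi}
\nabla g(x)\cdot(y-x)\leq\zeta\qquad\forall y\in\K .
\end{equation}
An exact maximizer of $g$ over $\K$ always qualifies.
\end{itemize}

\section{Control Algorithm for the Held--Karp Relaxation}
The algorithm \ALG{} has two parts. A service policy satisfies the
cuts of one list on time average. A cut controller chooses the lists
and combines the results.

\subsection{Algorithm Description and Analysis}
The control parameters are
\begin{equation}\label{e:par}
\eta=\frac{1}{100\Lambda},\quad B=3mu+2,\quad V=\frac{2B}{\gamma},\quad
T=\Big\lceil\frac{6}{\eta\epsilon}\ln\frac{6MBV}{\epsilon}\Big\rceil,
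\quad\zeta=\frac1T .
\end{equation}

\textbf{1) Service Policy}: For $p\in[\delta,u]^\E$ define
\begin{displaymath}
\alpha_S(p)=\psi_S(p)\exp(1-p(S)),\qquad
\beta_S(p)=(1-p(S))\exp(1-p(S)).
\end{displaymath}
By (\ref{e:phi}), however large $p(S)$ is,
\begin{equation}\label{e:ab}
0\leq\alpha_S(p)\leq3,\qquad-\tfrac12\leq\beta_S(p)\leq3 .
\end{equation}
In slot $t$, with $q=q(t)$ and $b=b(t)$, let
\begin{align}
\Gamma(p,y)&=\sum_{S\in\F}q_S\big[\alpha_S(p)(y(S)-1)
+\beta_S(p)\psi_S(y)\big]-Vc\cdot(y-p),\label{e:Gam}\\
D(y,p)&=\sum_eb_e\,d(y_e,p_e),\qquad
g_p(y)=\eta\Gamma(p,y)-D(y,x_t).\label{e:g}
\end{align}
Note that $\Gamma(p,p)=0$. Starting from any $x_0\in\K$, the policy
does the following for $t=0,\dots,T-1$:
\begin{itemize}
\item obtain $z_t$ by an entropy step for $g_{x_t}$;
\item obtain $x_{t+1}$ by an entropy step for $g_{z_t}$;
\item update the virtual queues, implicitly, by (\ref{e:X}).
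\end{itemize}
It returns $\bar z=\frac1T\sum_{t<T}z_t$.

\textbf{2) Cut Controller}: The controller holds a point $v\in\K$ and
a number $\lambda$, intended as a lower bound on $v(S)$ for all cuts.
Initially $\lambda=\delta$ and $v$ is any point of $\K$, found by an
entropy step for $g=0$. Let $\rho=1-\epsilon/3$. In each epoch the
controller builds a list $\F$ that w.h.p.\ contains every cut with
$v(S)\leq1.1\lambda$, using Lemmas \ref{l:trees} and \ref{l:circuit}
below. It runs the service policy on $\F$ and sets
\begin{equation}\label{e:epoch}
\theta=\frac{\lambda}{10\rho},\qquad
v\leftarrow\frac{v+\theta\bar z}{1+\theta},\qquad
\lambda\leftarrow\frac{1.1\lambda}{1+\theta}.
\end{equation}
After $K=\lceil\log_{1.1}\frac{3mu}{\epsilon\gamma\delta}\rceil$
epochs, \ALG{} outputs $v-\delta\mathbf{1}$.

We first check that a slot needs only the two permitted operations.

\begin{proposition}\label{p:sep}
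For every $p\in\K$,
\begin{equation}\label{e:sep}
g_p(y)=\mbox{const}+\sum_e\tilde b_e(p)\phi(y_e)
+\sum_e\Big(\eta\sum_{S\ni e}q_S\alpha_S(p)-\eta Vc_e-w_e(t)\Big)y_e,
\end{equation}
where $\tilde b_e(p)=\sum_{S\ni e}q_S(1+\eta\beta_S(p))\geq b_e/2$ and
\begin{equation}\label{e:w}
w_e(t)=b_e(t)\Big(1+\frac{U_e(t)}{\Lambda}\Big).
\end{equation}
In particular, $g_p$ is a valid input to an entropy step. Its
coefficients can be computed with $O(1)$ moment queries.
\end{proposition}
\begin{IEEEproof}
Expand (\ref{e:g}) using the definition of $d$ and
$b_e\phi'(x_{t,e})=w_e(t)$. This gives (\ref{e:sep}), and
(\ref{e:ab}) gives the bound on $\tilde b_e$. With
$\omega=\eta\sum_{s<t}z_s$ we have
$q_S=M^{-1}\exp(\eta t-\omega(S))$. Hence a query at $\omega$ yields
$b$. The other sums come from queries at $\omega+p$ with $a=p$ and
with $a=(\phi(p_e))_e$.
\end{IEEEproof}

The weight (\ref{e:w}) is a virtual weight times a bounded function of
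the backlog, as in \cite{XE}. We can now state the main results.

\begin{theorem}\label{t:gen}
\ALG{} outputs $x\in\Pp$ with $c\cdot x\leq\OPT+\gamma$. W.h.p.,
$x(S)\geq1-\epsilon$ for every cut $S$. It performs
$O(\ell^3/\epsilon)$ entropy steps, in which $|a_e|$, $a'_e$ and
$1/\zeta$ are at most $\exp(O(\ell))$. The remaining computation takes
$\Ot(m/\epsilon)$ work and $\Ot(1/\epsilon)$ depth.
\end{theorem}

\begin{theorem}\label{t:hk}
For arbitrary costs $c\geq0$ and $\epsilon\in(0,1)$, one can compute
$x\in\mathcal{C}$ with $c\cdot x\leq(1+\epsilon)\HK$ that is w.h.p.\
feasible for (\ref{e:hk}), within the following bounds.
\begin{itemize}
\item[(a)] If $G$ is directed, the algorithm uses $\Ot(m/\epsilon)$
work and $O(\epsilon^{-1}\log^4\frac m\epsilon)$ minimum-cost flow
computations, each with $O(m\log\frac m\epsilon)$ arcs and integer
data bounded by $(m/\epsilon)^{O(1)}$. The total time is
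$m^{1+o(1)}\epsilon^{-1}\log^{O(1)}(2/\epsilon)$.
\item[(b)] If $G$ is undirected, it uses $\Ot(m/\epsilon)$ work and
$\Ot(1/\epsilon)$ depth.
\end{itemize}
\end{theorem}

\emph{Remark 1 (Tour Cost)}: The cost guarantee holds for every
outcome of the random choices. So $c\cdot x/(1+\epsilon)$ is always a
valid lower bound on the optimal tour. The asymmetric relaxation has
integrality ratio at most $22$ \cite{TV}. Hence Theorem \ref{t:hk}
estimates the optimal asymmetric tour cost within a constant factor in
time $m^{1+o(1)}$.

\emph{Remark 2 (Role of the Product Form)}: As in \cite{XE}, the
parameter $V$ enlarges only the virtual queues and leaves the buffer
size $\Lambda$ unchanged. Our step size depends only on $\Lambda$, and
the virtual queues grow only like $\ln V$. We can therefore take $V$
polynomially large. Moreover, a cut may receive service of order $mu$
in one slot, which makes its weight collapse. This does no harm,
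because the Lyapunov function below is increasing in every $q_S$.

\subsection{Proof of Theorem 1}
We need four lemmas. The first two control the error of a slot. Write
$h_S(x,z)=\big(\sum_{e\in S}(\sqrt{x_e}-\sqrt{z_e})^2\big)^{1/2}$.

\begin{lemma}\label{l:mixed}
For all $S\subseteq\E$ and $x,z,y\in[\delta,u]^\E$,
\begin{equation}\label{e:mixed}
(\alpha_S(z)-\alpha_S(x))(y(S)-z(S))
+(\beta_S(z)-\beta_S(x))(\psi_S(y)-\psi_S(z))
\leq50\big(h_S(x,z)^2+h_S(z,y)^2\big).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Put $h_1=h_S(x,z)$, $h_2=h_S(z,y)$ and
$\Theta=|\alpha_S(z)-\alpha_S(x)|+2|\beta_S(z)-\beta_S(x)|$.
By (\ref{e:ab}), $\Theta\leq10$. We have
$y_e-z_e=2\sqrt{z_e}(\sqrt{y_e}-\sqrt{z_e})+(\sqrt{y_e}-\sqrt{z_e})^2$.
By $|\phi'|\leq2$ and the Cauchy--Schwarz inequality, the left side of
(\ref{e:mixed}) is thus at most
\begin{equation}\label{e:m1}
\Theta\sum_{e\in S}|y_e-z_e|\leq2\Theta\sqrt{z(S)}\,h_2+10h_2^2 .
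\end{equation}

To bound $\Theta\sqrt{z(S)}$, join $x$ to $z$ by the path
$p_e=((1-s)\sqrt{x_e}+s\sqrt{z_e})^2$, $s\in[0,1]$, which stays in
$[\delta,u]^\E$. Let $\sigma=p(S)$, and let a dot denote the
derivative in $s$. By Cauchy--Schwarz,
$\sum_{e\in S}|\dot p_e|\leq2\sqrt\sigma\,h_1$. Then (\ref{e:phi})
gives
\begin{displaymath}
|\dot\alpha_S|\leq(3\sigma+2)\exp(1-\sigma)\cdot2\sqrt\sigma\,h_1,\qquad
|\dot\beta_S|\leq(\sigma+2)\exp(1-\sigma)\cdot2\sqrt\sigma\,h_1 .
\end{displaymath}
Let $r$ be the minimum of $\sqrt\sigma$ along the path. Integrating,
\begin{displaymath}
r\Theta\leq h_1\sup_{\sigma\geq0}\,(10\sigma^2+12\sigma)\exp(1-\sigma)
\leq27h_1,
\end{displaymath}
since $\sigma^2\exp(1-\sigma)\leq1.5$ and $\sigma\exp(1-\sigma)\leq1$.
The Euclidean triangle inequality gives $\sqrt{z(S)}\leq r+h_1$, so
$\Theta\sqrt{z(S)}\leq37h_1$. Hence (\ref{e:m1}) is at most
$74h_1h_2+10h_2^2\leq50(h_1^2+h_2^2)$.
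\end{IEEEproof}

\begin{lemma}\label{l:pred}
In every slot, $g_{z_t}(y)\leq\zeta$ for all $y\in\K$.
\end{lemma}
\begin{IEEEproof}
Write $x=x_t$ and $z=z_t$. By Proposition \ref{p:sep} and
(\ref{e:vi}),
\begin{displaymath}
g_x(y)=g_x(z)+\nabla g_x(z)\cdot(y-z)-\sum_e\tilde b_e(x)d(y_e,z_e)
\leq\eta\Gamma(x,z)-D(z,x)+\zeta-\tfrac12D(y,z).
\end{displaymath}
Since $g_z(y)=g_x(y)+\eta(\Gamma(z,y)-\Gamma(x,y))$ and
$\Gamma(z,z)=0$, we obtain
\begin{displaymath}
g_z(y)\leq\zeta+\eta\big[\Gamma(z,y)-\Gamma(z,z)-\Gamma(x,y)+\Gamma(x,z)\big]
-D(z,x)-\tfrac12D(y,z).
\end{displaymath}
The cost terms cancel inside the bracket. What remains is the sum over
$S\in\F$ of $q_S$ times the left side of (\ref{e:mixed}). So the
bracket is at most $50H$, where
$H=\sum_Sq_S(h_S(x,z)^2+h_S(z,y)^2)$. By (\ref{e:q}) and (\ref{e:d}),
$D(z,x)+\frac12D(y,z)\geq H/(2\Lambda)=50\eta H$.
\end{IEEEproof}

The next two lemmas provide the list $\F$. The first is Karger's tree
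packing \cite{K00}, in the form that we need.

\begin{lemma}\label{l:trees}
Given $v\geq0$ and $\lambda>0$, one can compute $O(\log^2m)$ spanning
trees of $G$, ignoring directions, in $\Ot(m)$ work and $\Ot(1)$
depth, with the following property. If $v(S)\geq\lambda$ for every
cut, then with probability at least $\frac12$, every cut with
$v(S)\leq1.1\lambda$ has at most two edges in one of the trees.
\end{lemma}

\begin{lemma}\label{l:circuit}
For any spanning tree there is a list of $n(n-1)$ cuts that includes
every cut with at most two edges in the tree. A moment query for this
list takes $\Ot(m)$ work and $\Ot(1)$ depth.
\end{lemma}

Appendices A and B prove these two lemmas. We now analyze one epoch,
then the sequence of epochs, and finally the running time.

\emph{One epoch.} Define the Lyapunov function
\begin{equation}\label{e:L}
L(t)=\sum_{S\in\F}q_S(t)\sum_{e\in S}
\Big[x^*_e\Big(1+\frac{U_e(t)}{\Lambda}\Big)+\frac{x_{t,e}}{\Lambda}\Big].
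\end{equation}
Since $x^*(S)\geq1$ and $\sum_Sq_S(0)=1$,
\begin{equation}\label{e:Lb}
L(t)\geq\sum_{S\in\F}q_S(t),\qquad L(0)\leq3mu .
\end{equation}
Let $\hat\psi_S(y;x)=\psi_S(x)+\nabla\psi_S(x)\cdot(y-x)$ be the
tangent of $\psi_S$ at $x$. Because
$\phi(\xi)-\xi\phi'(\xi)=\xi/\Lambda$, the inner sum in (\ref{e:L})
equals $\hat\psi_S(x^*;x_t)$. In particular, this tangent value is
positive.

Fix a slot $t$ and put $\tilde q_S=q_S(t)(1+\eta\beta_S(z_t))$. For
every real $s$, we have
$\exp(\eta s)-1\leq\eta s\exp(\eta s)\leq\eta s\exp(s)$, as
$0<\eta\leq1$. Taking $s=1-z_t(S)$ gives $q_S(t+1)\leq\tilde q_S$.
Therefore
\begin{equation}\label{e:drop}
L(t+1)\leq\sum_S\tilde q_S\,\hat\psi_S(x^*;x_{t+1}).
\end{equation}
By (\ref{e:Gam}) and (\ref{e:g}),
$g_{z_t}(y)=\sum_S\tilde q_S\psi_S(y)+A(y)$, where $A$ is the affine
function
\begin{displaymath}
A(y)=\eta\sum_Sq_S(t)\alpha_S(z_t)(y(S)-1)-\eta Vc\cdot(y-z_t)
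-\sum_Sq_S(t)\hat\psi_S(y;x_t).
\end{displaymath}
Take the tangent of $g_{z_t}$ at $x_{t+1}$ and evaluate it at $x^*$.
Lemma \ref{l:pred} and (\ref{e:vi}) give
\begin{equation}\label{e:tan}
\sum_S\tilde q_S\,\hat\psi_S(x^*;x_{t+1})+A(x^*)
=g_{z_t}(x_{t+1})+\nabla g_{z_t}(x_{t+1})\cdot(x^*-x_{t+1})\leq2\zeta .
\end{equation}
Since $\alpha_S\geq0$ and $x^*(S)\geq1$, we have
$A(x^*)\geq\eta Vc\cdot(z_t-x^*)-L(t)$. Combining this with
(\ref{e:drop}) and (\ref{e:tan}) yields the drift-plus-penalty
inequality
\begin{equation}\label{e:drift}
L(t+1)-L(t)+\eta Vc\cdot z_t\leq\eta Vc\cdot x^*+2\zeta .
\end{equation}
Summing over slots, for every $t\leq T$,
\begin{equation}\label{e:sum}
L(t)+\eta V\sum_{s<t}c\cdot z_s\leq B+\eta Vt\,c\cdot x^* .
\end{equation}

Put $\tau=\eta T\geq1$. Dropping $L(T)\geq0$ from (\ref{e:sum}) gives
\begin{equation}\label{e:cost}
c\cdot\bar z\leq c\cdot x^*+\frac{B}{\tau V}\leq c\cdot x^*+\frac\gamma2 .
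\end{equation}
Next, drop the nonnegative costs on the left of (\ref{e:sum}), and use
$c\cdot x^*\leq mu\leq B-1$ and $B\leq V$. With (\ref{e:Lb}) this
gives
\begin{equation}\label{e:qb}
\sum_Sq_S(t)\leq\tau BV\qquad\forall t\leq T .
\end{equation}
Hence $\tau(1-\bar z(S))=\eta X_S(T)\leq\ln(M\tau BV)$. Using
$\ln\tau\leq\epsilon\tau/6+\ln(6/\epsilon)$ and the choice of $T$,
\begin{equation}\label{e:cover}
\bar z(S)\geq1-\frac\epsilon6-\frac1\tau\ln\frac{6MBV}{\epsilon}
\geq\rho\qquad\forall S\in\F .
\end{equation}

\emph{The sequence of epochs.} In each epoch, run Lemma \ref{l:trees}
independently $O(\log(mK))$ times. Let $\F$ be the concatenation of
the lists of Lemma \ref{l:circuit} for all the trees obtained.

We claim that w.h.p.\ $v(S)\geq\lambda$ holds for all cuts throughout.
It holds initially, because cuts are nonempty. Suppose that it holds
at the start of an epoch and that one of the runs of Lemma
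\ref{l:trees} succeeds. A cut in $\F$ has
$v(S)+\theta\bar z(S)\geq1.1\lambda$ by (\ref{e:cover}). A cut outside
$\F$ already has $v(S)>1.1\lambda$. So (\ref{e:epoch}) preserves the
inequality, and a union bound over the epochs proves the claim.

By (\ref{e:epoch}), each epoch divides $\rho/\lambda-1$ by $1.1$. This
quantity starts in $[0,1/\delta]$ and so ends in $[0,\epsilon/3]$. The
final $\lambda$ therefore lies in $[1-2\epsilon/3,1]$. Subtracting
$\delta\mathbf{1}$ lowers a cut by at most $\epsilon/3$, so every cut
of the output is at least $1-\epsilon$.

The final $v$ is a convex combination of the initial point and the
vectors $\bar z$, so it lies in $\K$. The coefficient of the initial
point is
\begin{displaymath}
\prod_{\mathrm{epochs}}\frac1{1+\theta}=\frac{\lambda}{\delta\,1.1^K}
\leq\frac{\gamma}{2mu},
\end{displaymath}
and that point costs at most $mu$. With (\ref{e:cost}) we get
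$c\cdot v\leq c\cdot x^*+\gamma$. Removing the shift gives
$c\cdot x\leq\OPT+\gamma$. This argument does not depend on the
success of Lemma \ref{l:trees}.

\emph{Running time.} The quantities $\Lambda$, $\ln M$ and $K$ are
$O(\ell)$. Thus $T=O(\ell^2/\epsilon)$, and there are
$O(\ell^3/\epsilon)$ slots in all. By Proposition \ref{p:sep} and
Lemma \ref{l:circuit}, each takes two entropy steps, $\Ot(m)$ further
work and $\Ot(1)$ further depth. The coefficients in (\ref{e:sep}) are
at most $\exp(O(\ell))$ in absolute value, by (\ref{e:ab}) and
(\ref{e:qb}). This proves Theorem \ref{t:gen}.\hfill\IEEEQED

\subsection{Proof of Theorem 2}
Entropy steps over flows are supplied by the following lemma, proved
in Appendix C.

\begin{lemma}\label{l:flow}
Let $R\geq\max\{m,14\}$ be an integer. Let $\Pp\neq\emptyset$ be the
set of feasible flows in a network with $m$ arcs, integer node
demands, and integer capacities $u_e\leq R$. Let
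$g(x)=\sum_eg_e(x_e)$, where $g_e$ is concave and
$|g_e'|,|g_e''|\leq R$ on $[0,u_e]$. Then one can find $x\in\Pp$ with
$\nabla g(x)\cdot(y-x)\leq1/R$ for all $y\in\Pp$, using
$O(m\log^2R)$ work and $O(\log R)$ minimum-cost flow computations.
Each has $O(m\log R)$ arcs and integer data bounded by $R^{O(1)}$.
\end{lemma}

Since $\mathcal{C}$ is a cone, we may replace the requirement $2$ in
(\ref{e:hk}) by $1$ and double the solution at the end. We bring this
program to the form (\ref{e:gen}).

Let $c_0$ be the least edge cost such that the edges of cost at most
$c_0$ form a (strongly) connected spanning subgraph. It is found by
binary search over the sorted costs. This takes $\Ot(m)$ work, and
$\Ot(1)$ depth in the undirected case. Delete all edges of cost above
$nc_0$. The optimum does not change: the value on such an edge can be
moved to a cheaper path with the same ends and direction, and that
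path meets every cut containing the edge.

If $c_0=0$, all remaining costs are zero and any feasible point is
optimal. Otherwise, some nonempty proper node set has only edges of
cost at least $c_0$ leaving it, so the optimum is at least $c_0/2$.
After dividing the costs by $nc_0$, we have $c\in[0,1]^\E$ and an
optimum of at least $1/(2n)$.

Some optimal solution lies in $[0,m]^\E$. In the undirected case,
truncate each coordinate at $1$. In the directed case, decompose an
optimal circulation into at most $m$ cycles and truncate each cycle's
coefficient at $1$. A truncated edge or cycle still satisfies, by
itself, every cut that it meets.

Apply Theorem \ref{t:gen} with $\Pp=\mathcal{C}\cap[0,m]^\E$,
$u=m+1$, cut tolerance $\epsilon/4$ and $\gamma=\epsilon/(8n)$.
Multiply the output by $2/(1-\epsilon/4)$. The result lies in
$\mathcal{C}$, is w.h.p.\ feasible for (\ref{e:hk}), and costs at most
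$\frac{1+\epsilon/4}{1-\epsilon/4}\HK\leq(1+\epsilon)\HK$.

If $G$ is undirected, $\K$ is a box. An entropy step sets $y_e$ to
$\exp(a_e/a'_e-1)$, clipped to its interval, or to the better endpoint
if $a'_e=0$. This proves (b).

If $G$ is directed, apply Lemma \ref{l:flow} to
$g_e(\xi)=a_e(\xi+\delta)-a'_e(\xi+\delta)\ln(\xi+\delta)$. By Theorem
\ref{t:gen}, some $R=(m/\epsilon)^{O(1)}$ bounds both derivatives and
$1/\zeta$. This gives the stated number of flow computations. Finally,
a minimum-cost flow with $m'$ arcs and integer data bounded by $W$ can
be computed exactly in time $(m')^{1+o(1)}\log^{O(1)}W$ \cite{CKL},
and deterministically so \cite{Det}. This proves (a).\hfill\IEEEQED

\section{Further Discussions}
\subsection{Arbitrary Costs and Exact Degree Constraints}
When a tour may not revisit nodes, the appropriate relaxation is the
subtour program \cite{DFJ}. On a directed graph it asks for $x\geq0$
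with in-degree and out-degree $1$ at every node, and with total value
at least $1$ leaving every nonempty proper node set.

\begin{corollary}
Suppose that the subtour program is feasible, with costs in $[0,1]$
and optimum $\OPT$. In time
$m^{1+o(1)}\epsilon^{-1}\log^{O(1)}\frac{2}{\epsilon\gamma}$ one can
find $x\geq0$ of cost at most $\OPT+\gamma$ that satisfies the degree
equations exactly. W.h.p., its value leaving every nonempty proper
node set is at least $1-\epsilon$.
\end{corollary}
\begin{IEEEproof}
The nonnegative solutions of the degree equations are circulations in
$G$. They are also the feasible flows of a bipartite network with unit
demands and capacities. Let $\Pp$ be this set scaled by $\frac12$.
Apply Theorem \ref{t:gen} with cost tolerance $\gamma/2$, use Lemma
\ref{l:flow} in the unscaled variables, and double the output.
\end{IEEEproof}

\subsection{Edge Capacities}
The $k$-edge-connected subgraph program, for an integer $k\geq1$,
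minimizes $c\cdot y$ over $y\in[0,1]^\E$ subject to $y(S)\geq k$ for
every cut of an undirected graph.

\begin{corollary}
Suppose that this program is feasible, with costs in $[0,1]$ and
optimum $\OPT$. A solution of cost at most $(1+\epsilon)\OPT+\gamma$
that is w.h.p.\ feasible can be found in $\Ot(km/\epsilon)$ work and
$\Ot(k/\epsilon)$ depth.
\end{corollary}
\begin{IEEEproof}
Apply Theorem \ref{t:gen} to the box $\Pp=[0,1/k]^\E$ with tolerances
$\epsilon/(4k)$ and $\gamma/(2k)$, and multiply the output by $k$.
This gives $y\in[0,1]^\E$ with $c\cdot y\leq\OPT+\gamma/2$ and
$y(S)\geq k-\epsilon/4$ for all cuts. Return
$y'_e=\min\{1,y_e/(1-\epsilon/4)\}$, which has the stated cost.
Suppose that a cut has exactly $j<k$ edges with $y'_e=1$. Its other
edges have $y$-value at least
$k-j-\epsilon/4\geq(k-j)(1-\epsilon/4)$, so $y'(S)\geq k$.
\end{IEEEproof}

This work bound improves on the $\Ot(m/\epsilon^2)$ bound of
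\cite{Cha} only when $k$ is smaller than $1/\epsilon$.

\subsection{Flows with Arbitrary Covering Constraints}
The proofs of (\ref{e:cost}) and (\ref{e:cover}) never use that the
members of $\F$ are cuts. They apply to any list of edge sets with
$x^*(S)\geq1$. For an explicit list of total size $N$, a moment query
takes $O(m+N)$ work. Now consider a minimum-cost flow problem with
polynomially bounded integer data, together with jointly feasible side
constraints $x(S)\geq1$ for $S\in\F$. One run of the service policy,
with Lemma \ref{l:flow}, returns a flow $\bar z-\delta\mathbf{1}$ that
meets the capacities and demands exactly. It meets each side
constraint within $\epsilon$, and its cost exceeds the optimum by at
most $\gamma$. The algorithm is deterministic and takes time
$(m^{1+o(1)}+N)\epsilon^{-1}\log^{O(1)}\frac{mN}{\epsilon\gamma}$.

\section{Conclusions and Future Work}
Weighting each edge by the product of a virtual queue weight and a
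bounded backlog solves cut covering programs over a convex set in
$\Ot(1/\epsilon)$ separable steps. This gives an almost-linear-time
approximation scheme for the asymmetric Held--Karp bound, and a
$1/\epsilon$ rate in both work and depth for the symmetric bound.

Our results are asymptotic and concern the relaxation only. We have
not shown how to round the asymmetric solution to a constant-factor
tour in almost-linear time. Two other questions left open are whether
the directed case can avoid general minimum-cost flow, and whether the
factor $k$ in Section V.B can be removed.

\appendices
\section{Proof of Lemma 3}
We follow \cite{K00} and use two known theorems.
\begin{itemize}
\item \emph{Sampling} \cite{K99}: There is a constant $C_0$ with the
following property. If the edges of an $n$-node multigraph are kept
independently, and every cut has expected size at least $C_0\ln n$,
then with probability at least $\frac12$ all cuts are within a factor
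$1\pm0.01$ of their expected sizes.
\item \emph{Tree packing} \cite{NW}: A $2j$-edge-connected multigraph
has $j$ edge-disjoint spanning trees.
\end{itemize}

Let $\kappa=\max\{200,\lceil C_0\ln n\rceil\}$. Replace each edge $e$
by $2\kappa$ copies, and keep each copy independently with probability
$\min\{1,v_e/(2\lambda)\}$. If the sample is disconnected, return any
spanning tree of $G$. Otherwise choose
$J=\lceil100\kappa\ln(2\kappa m)\rceil$ trees in turn. Each is a
minimum spanning tree of the sample, where a copy used by $j$ earlier
trees has length $1.1^j$. Bor\r{u}vka's algorithm finds each tree in
$\Ot(m)$ work and $\Ot(1)$ depth.

Assume that $v(S)\geq\lambda$ for every cut. The expected size of $S$
is $\kappa\sum_{e\in S}\min\{2,v_e/\lambda\}\geq\kappa$. So with
probability at least $\frac12$, every cut has at least $0.99\kappa$
copies, and every cut with $v(S)\leq1.1\lambda$ has at most
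$1.111\kappa$ copies. In that event the sample has at least
$0.49\kappa$ edge-disjoint spanning trees. Each chosen tree thus has
at most a fraction $1/(0.49\kappa)$ of the total length, and choosing
it multiplies the total length by at most $1+0.1/(0.49\kappa)$. If a
copy is used $j$ times in all, then
\begin{displaymath}
1.1^j\leq2\kappa m\exp\Big(\frac{0.1J}{0.49\kappa}\Big),
\qquad\mbox{so}\qquad j\leq\frac{2.25J}{\kappa}.
\end{displaymath}
A cut with $v(S)\leq1.1\lambda$ therefore has on average at most
$1.111\cdot2.25<3$ edges per tree. Some tree contains at most two of
its edges.\hfill\IEEEQED

\section{Proof of Lemma 4}
\emph{The list.} Root the tree and number its edges $1,\dots,n-1$
along a heavy path decomposition \cite{ST}. For each $e\in\E$, the
tree path between the ends of $e$ is then a set $I_e$ of numbers made
of $O(\log n)$ intervals. The numbering and the intervals are computed
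in $\Ot(m)$ work and $\Ot(1)$ depth by the Euler tour technique
\cite{TVi}. Let $n$ be a dummy number that lies on no path.

For distinct $i,j\in[n]$, consider the nodes whose path from the root
contains exactly one of $i,j$. This set is nonempty and excludes the
root, so it defines a cut $S_{ij}$. By parity, $e\in S_{ij}$ if and
only if $I_e$ contains exactly one of $i,j$. A cut is determined by
its tree edges and has at least one. Hence the list $(S_{ij})$
includes every cut with at most two tree edges.

\emph{A circuit for the generating polynomial.} Let
\begin{displaymath}
Z(\xi)=\sum_{i\neq j}\ \prod_{e\in S_{ij}}\xi_e .
\end{displaymath}
View $(i,j)$ as a cell of an $n\times n$ grid. The cells with
$e\in S_{ij}$ form $(I_e\times I_e^c)\cup(I_e^c\times I_e)$, a
disjoint union of $O(\log^2n)$ rectangles. Label these rectangles
$\xi_e$. Make each diagonal cell a rectangle with label $0$. Then $Z$
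is the sum, over all cells, of the product of the labels of the
rectangles containing the cell.

We evaluate this sum with a segment tree, as in the classical
algorithm for the area of a union of rectangles \cite{PS}. Take a
balanced binary tree whose leaves are the columns. Store each
rectangle at the $O(\log n)$ nodes whose ranges partition its column
range. For a node $k$ and a row $i$, let $\pi_k(i)$ be the product of
the labels of the rectangles stored at $k$ that meet row $i$. Define
$\sigma_k(i)=\pi_k(i)$ at a leaf, and
\begin{equation}\label{e:rec}
\sigma_k(i)=\pi_k(i)\big(\sigma_{k'}(i)+\sigma_{k''}(i)\big)
\end{equation}
at a node with children $k',k''$. Then
$Z=\sum_i\sigma_{\mathrm{root}}(i)$.

Let $\nu_k$ be the number of rectangles stored in the subtree of $k$,
so that $\sum_k(\nu_k+1)=\Ot(m)$. Their row ranges split the rows into
at most $2\nu_k+1$ intervals, on each of which $\pi_k$ and $\sigma_k$
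are constant. This partition refines those of the children of $k$. We
keep one value per interval.

To compute the values of $\pi_k$, take a second balanced tree over
these intervals. Assign each rectangle stored at $k$ to the
$O(\log m)$ nodes that partition its row range. Multiply the labels at
each node, and then multiply along root-to-leaf paths. After that,
(\ref{e:rec}) costs two gates per interval. Finally, add the values at
the root, weighted by the lengths of their intervals. We obtain a
circuit of additions and multiplications for $Z$, with size $\Ot(m)$
and depth $O(\log m)$. Its wiring is found by sorting and binary
search, in $\Ot(m)$ work and $\Ot(1)$ depth.

\emph{Answering a query.} Reverse-mode differentiation \cite{BS} gives
a circuit of size $\Ot(m)$ for all partial derivatives of $Z$. Its
depth is $O(\log^2m)$ if the contributions to each gate are added
along a balanced tree. Since $Z$ is multilinear,
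\begin{displaymath}
\xi_e\frac{\partial Z}{\partial\xi_e}=\sum_{S\ni e}\ \prod_{f\in S}\xi_f .
\end{displaymath}
Evaluate this over the ring $\mathbb{R}[s]/(s^2)$ at
$\xi_f=\exp(-\omega_f)(1+sa_f)$. The result is
$\sum_{S\ni e}\exp(-\omega(S))(1+s\,a(S))$, whose two coefficients are
the required sums.\hfill\IEEEQED

\section{Proof of Lemma 5}
We use successive piecewise linear approximations, in the spirit of
\cite{HS}. Let $\mu=R^{-9}$. We maintain a flow $x\in\Pp$ whose
entries are multiples of $\mu$. One flow computation provides an
integral starting point.

Given $x$, let $f_e(\Delta)=g_e(x_e+\Delta)-g_e(x_e)$ on the interval
$[-x_e,u_e-x_e]$. Let $\hat f_e$ interpolate $f_e$ linearly between
the following breakpoints: $0$, the two endpoints, and the points
$\pm2^j\mu$ ($j\geq0$) in the interval. Then $\hat f_e$ is concave,
has $O(\log R)$ pieces, and satisfies $\hat f_e\leq f_e$. We claim
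that throughout the interval
\begin{equation}\label{e:half}
\hat f_e(\Delta/2)\geq\tfrac12f_e(\Delta)-R\mu .
\end{equation}
If $|\Delta|<\mu$, this holds because both functions are
$R$-Lipschitz and vanish at $0$. Otherwise some breakpoint $\Delta'$
lies between $\Delta/2$ and $\Delta$, and concavity gives
$\hat f_e(\Delta/2)\geq\frac{\Delta}{2\Delta'}f_e(\Delta')
\geq\frac12f_e(\Delta)$.

Round the slopes of $\hat f_e$ down to multiples of $\mu$, keeping the
value $0$ at $0$. This preserves concavity and changes each value by
at most $R\mu$. Now maximize the sum of the rounded functions over all
$\Delta$ with $x+\Delta\in\Pp$. This is a minimum-cost circulation
problem with one arc per piece, where the pieces to the left of $0$
give reversed arcs. Its capacities and costs become integers bounded
by $R^{O(1)}$ after division by $\mu$. Take an integral optimum of the
scaled problem and replace $x$ by $x+\Delta$.

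Let $\hat x$ maximize $g$ over $\Pp$, and let
$\chi=g(\hat x)-g(x)$ be the gap before this update. The vector
$(\hat x-x)/2$ is a candidate for $\Delta$. By (\ref{e:half}) and the
rounding bound, the update raises $g$ by at least $\chi/2-3mR\mu$. The
new gap is thus at most $\chi/2+3R^2\mu$. The initial gap is at most
$R^3$, so $\chi\leq7R^2\mu$ after $O(\log R)$ updates.

Finally, for $y\in\Pp$ and $s\in(0,1]$, the bound on $g_e''$ gives
\begin{displaymath}
\chi\geq g(x+s(y-x))-g(x)\geq s\,\nabla g(x)\cdot(y-x)-\tfrac12s^2R^4 .
\end{displaymath}
With $s=R^{-5}$ we get
$\nabla g(x)\cdot(y-x)\leq7R^{-2}+\frac1{2R}\leq\frac1R$.
\hfill\IEEEQED

\end{document}
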